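# Genus one mirror symmetry for Calabi–Yau complete intersections in toric Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the genus one mirror conjecture of Bershadsky–Cecotti–Ooguri–Vafa, in the refined form of Eriksson–Freixas i Montplet–Mourougane, for every Calabi–Yau complete intersection of dimension at least three defined by an ample partition in a toric manifold. The number of Kähler parameters is arbitrary. We follow Fu and Zhang in computing the BCOV invariant on a non-crepant model, with the weights of motivic integration.

## 1. Introduction

The conjecture of [BCOV] says that the genus one Gromov–Witten invariants of a Calabi–Yau manifold are computed by the analytic torsion of its mirror. A precise form in all dimensions was given in [EFM2, §6].

**Previous results.** Up to an additive constant, the conjecture has been proved for:

- the quintic threefold, by Fang–Lu–Yoshikawa [FLY];
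- hypersurfaces in projective space, by Eriksson–Freixas i Montplet–Mourougane [EFM2];
- the intersection of two cubics in $\mathbb P^5$, by Eriksson–Pochekai [EP], with computer calculations.

These families have one parameter, and the proofs use the Gromov–Witten formulas of Zinger [Zi] and Popa [Po]. Surfaces and products are treated in [AE]. For toric ambient spaces, Kim–Lho [KL] proved a localisation formula. They evaluated it for projective space, and Lho [Lh] evaluated it for special curve classes in two-parameter examples.

**Setting.** Let $V$ be a smooth projective toric variety of dimension $d$ and Picard rank $\rho$, with primitive ray generators $v_i$ and toric divisors $D_i$. Let $\Pi_1,\dots,\Pi_r$ be a partition of the rays such that every $L_j=\sum_{i\in\Pi_j}D_i$ is **ample**. Let $X$ be a smooth complete intersection of $L_1,\dots,L_r$. Assume $n=d-r\ge3$ and put $\varepsilon=(-1)^n$.

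Choose a basis $H_a=\sum_i\mu_{ia}D_i$ of $\operatorname{Pic}V$ consisting of ample classes. Put $q^\beta=\prod_a q_a^{H_a\cdot\beta}$ and $q^{\mu_i}=\prod_aq_a^{\mu_{ia}}$. With the usual convention for products with negative upper limit, set
$$I=\sum_{\beta\text{ effective}} q^\beta\frac{\prod_j\prod_{k=1}^{L_j\cdot\beta}(L_j+kz)}{\prod_i\prod_{k=1}^{D_i\cdot\beta}(D_i+kz)}=I_0+\frac{I_1}z+\cdots .$$
The mirror map and the genus one potential are
$$T(q)=\sum_aH_a\log q_a+\frac{I_1}{I_0},\qquad F^A(T)=-\frac1{24}\int_Xc_{n-1}(X)\,T+\sum_{\beta\ne0}GW_{1,\beta}(X)\,e^{T\cdot\beta}.$$

On the mirror side, put
$$f_j=1-\sum_{i\in\Pi_j}q^{\mu_i}x^{v_i},\qquad U_q=\{f_1=\dots=f_r=0\}\subset(\mathbb C^*)^d,\qquad \omega=\operatorname{Res}\frac{d\log x}{f_1\cdots f_r}.$$
The Batyrev–Borisov mirror $Y_q$ is the closure of $U_q$ in the toric variety of the Newton polytope of $f_1\cdots f_r$. For small $q\in(\mathbb C^*)^\rho$ it is a Calabi–Yau variety with canonical singularities [BB]. So it has a logarithmic BCOV invariant $\tau(Y_q)$ in the sense of Fu–Zhang [FZ].

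Let $\mathcal H$ be the variation of Hodge structure generated by $\omega$ in $H^n$ of a resolution. We show in §4 that its monodromy weight filtration $W$ at $q=0$ is opposite to the Hodge filtration. Hence $\operatorname{Gr}_F^p\mathcal H\cong\operatorname{Gr}^W_{2p}\mathcal H$. Let $\eta_p$ be the section of $\det\operatorname{Gr}^p_F\mathcal H$ corresponding to a flat generator of $\det\operatorname{Gr}^W_{2p}\mathcal H$. These are the distinguished sections of [EFM2]. We write $\|\cdot\|$ for Hodge norms.

**Theorem A.** *For small $q$, the series $F^A(T(q))$ converges, and*
$$\tau(Y_q)=4\varepsilon\operatorname{Re}F^A(T(q))+\frac{\varepsilon\chi(X)}6\log\Big\|\frac{\omega}{I_0}\Big\|-2\varepsilon\sum_{p=0}^np\log\|\eta_p\|+\mathrm{const}.$$

Suppose the mirror has a smooth Calabi–Yau birational model. That model has the same $\tau$, by [FZ, Theorem B]. By §3.2 and the birational invariance of stringy Hodge numbers, its cohomology outside $\mathcal H$ has type $(p,p)$, and so contributes only constants. Theorem A is then the refined conjecture of [EFM2].

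The theorem covers:

- all Calabi–Yau complete intersections in projective space;
- anticanonical hypersurfaces in all toric Fano manifolds;
- all Calabi–Yau complete intersections of ample divisors in products of projective spaces.

As in the earlier results, the constant is not determined. Partitions that are nef but not ample are not treated.

For threefolds we obtain the multi-parameter formula predicted in [BCOV, HKTY]. Let $\Delta(q)$ be the reduced discriminant of the family $U_q$, normalised by $\Delta(0)=1$. Write $T=\sum T_aH_a$.

**Corollary B.** *If $n=3$, then*
$$F^A=-\sum_a\frac{c_2(X)\cdot H_a}{24}\log q_a+\Big(\frac{\chi(X)}{24}-\frac{3+\rho}2\Big)\log I_0-\frac12\log\det\frac{\partial T_a}{\partial\log q_b}-\frac1{12}\log\Delta .$$

**Method.** Section 2 computes the degeneration of the Fu–Zhang invariant of a pair. On a toric model the answer becomes a tropical integral, which we identify with $c_{n-1}(X)$ in §3. Sections 4 and 5 evaluate the Kim–Lho formula by extracting from it a rational one-form and finding its poles. Section 6 compares the two sides.

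## 2. Degeneration of the BCOV invariant of a pair

Let $Y$ be a projective manifold. Let $\gamma$ be a top form with $\operatorname{div}\gamma=\sum(A_j-1)\mathsf D_j$, where $A_j\ge1$ and $\sum\mathsf D_j$ has simple normal crossings (snc). Put
$$\mathsf D_J=\bigcap_{j\in J}\mathsf D_j,\qquad A_J=\prod_{j\in J}A_j,\qquad w_J=\prod_{j\in J}\frac{1-A_j}{A_j}.$$
Following [Zh] and [FZ, §4], set $\chi(Y,\gamma)=\sum_J w_J\chi(\mathsf D_J)$ and
$$\tau(Y,\gamma)=\sum_Jw_J\Big(\tau_{\rm BCOV}(\mathsf D_J)-a_J-\sum_{j\in J}A_jb_{J,j}\Big).\tag{2.1}$$
The terms are defined using a Kähler metric:

- $\tau_{\rm BCOV}$ is the logarithm of the Quillen norm of the integral generator of $\mathcal L\otimes\overline{\mathcal L}$, where $\mathcal L=\bigotimes_p\det R\Gamma(\Omega^p)^{(-1)^pp}$.
- $12a_J=\int_{\mathsf D_J}c_{\rm top}(T\mathsf D_J)\log|\gamma_J|^2$, where $\gamma_J$ is the iterated residue of $\gamma$. It is a section of $K_{\mathsf D_J}\otimes\bigotimes_{j\in J}N_j^{-A_j}$, with $N_j=\mathcal O(\mathsf D_j)$.
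- $12b_{J,j}$ is the integral of the top Bott–Chern form of $0\to T\mathsf D_J\to T\mathsf D_{J\setminus j}\to N_j\to0$.

We will use the identity from [BCOV], valid for a bundle $T$ of rank $m$:
$$\operatorname{Td}(T)\sum_p(-1)^pp\operatorname{ch}\Lambda^pT^*=-c_{m-1}+\tfrac m2c_m-\tfrac1{12}c_1c_m+\cdots.\tag{2.2}$$

Let $f:\mathcal Y\to C$ be a morphism from a projective manifold to a smooth projective curve, and let $t$ be a coordinate at $0\in C$. Assume that near $Y_0=f^*(0)$:

- $Y_0=\sum E_i$ is reduced;
- $\sum E_i+\sum\mathsf D_j$ is snc, with each $\mathsf D_j$ horizontal;
- $\gamma$ is a section of $K_{\mathcal Y/C}$ with divisor $\sum m_iE_i+\sum(A_j-1)\mathsf D_j$.

Let $E^\circ_{I,J}$ be the set of points lying on exactly the components indexed by $I$ and $J$.

**Theorem 2.1.** *We have $\tau(Y_t,\gamma_t)=\frac{\mathsf K}{12}\log|t|^2+o(\log|t|)$, where*
$$\mathsf K=\sum_J\frac1{A_J}\Big(\sum_{i<i'}\chi(E^\circ_{\{i,i'\},J})-\sum_im_i\,\chi(E^\circ_{\{i\},J})\Big).$$

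For Calabi–Yau fibres, formulas of this kind appear in [EFM1, EF].

*Proof.* **Step 1: change of metrics.** Extend the Quillen metric to non-Kähler metrics by the anomaly formula of [BGS]. We claim that (2.1) may be computed with arbitrary, unrelated Hermitian metrics on the $T\mathsf D_J$ and the $N_j$.

Let a tilde denote the Bott–Chern class of a change of metrics. By (2.2) and Poincaré–Lelong, $12(\tau_{\rm BCOV}(\mathsf D_J)-a_J)$ changes by
$$\sum_{j\in J}A_j\int_{\mathsf D_J}\tilde c_{\rm top}(T\mathsf D_J\oplus N_j)+\sum_{j\notin J}(A_j-1)\int_{\mathsf D_{J\cup j}}\tilde c_{\rm top}(T\mathsf D_J).$$
The term $12b_{J,j}$ changes by $\int_{\mathsf D_J}\big(\tilde c_{\rm top}(T\mathsf D_J\oplus N_j)-\tilde c_{\rm top}(T\mathsf D_{J\setminus j})\big)$. These changes cancel in (2.1), because $A_jw_{J\cup j}=(1-A_j)w_J$.

We therefore use metrics that are smooth across $Y_0$, on the $N_j$ and on the relative logarithmic tangent bundles $T^{\log}$ of the families $\mathsf D_J\to C$.

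**Step 2: the correction terms.** Fix $J$. Write $Z=\mathsf D_J$, let $m$ be its relative dimension, and write $E_i$ for $E_i\cap Z$. A circle now refers to the vertical stratification only.

The logarithmic normal sequences are exact across $Z_0$, so $b_{J,j}=O(1)$.

Let $s_i$ be the canonical section of $\mathcal O(E_i)$. Then $\log|\gamma_J|^2$ is $\sum m_i\log|s_i|^2$ plus smooth and horizontal terms, and the latter have bounded fibre integrals. The ratio $\log|s_i|^2/\log|t|^2$ is bounded. Away from the double locus it tends to the indicator function of $E_i$. The volume of $Z_t$ near the double locus is uniformly small. Since $\int_{E_i}c_m(T^{\log})=\chi(E_i^\circ)$,
$$12a_J=\sum_im_i\chi(E_i^\circ)\log|t|^2+o(\log|t|).$$

**Step 3: the Quillen term.** We use the immersion method of Bismut [Bi] and Yoshikawa [Yo]. After modifying $Z$ away from $Z_0$, the bundles $\Lambda^p(T^{\log})^*$ extend to Hermitian bundles on $Z$. Let $\mathcal E=\sum(-1)^pp\,\Lambda^p(T^{\log})^*$, and let $e$ generate $\det Rf_*\mathcal E$ at $0$.

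Consider the virtual bundles
$$T_f=T_Z-f^*T_C,\qquad T'_f=T_Z(-\log Z_0)-f^*T_C(-\log0).$$
Give them smooth metrics that agree outside a small neighbourhood of $Z_0$. Put $B(t)=\int_{Z_t}\widetilde{\operatorname{Td}}(T_f,T_f')\operatorname{ch}\mathcal E$. This function is supported near $0$, and for $t\neq0$
$$dd^cB=f_*\big((\operatorname{Td}T_f-\operatorname{Td}T'_f)\operatorname{ch}\mathcal E\big).\tag{2.3}$$

Apply the Bismut–Lebeau formula [BL] to $Z_t\subset Z$ and the resolution $\mathcal E(-Z_t)\to\mathcal E$. The Quillen metrics on the fixed manifold $Z$, the Bott–Chern current and the $R$-genus all contribute bounded terms. What remains is the Bott–Chern integral of $0\to TZ_t\to T_Z\to f^*T_C\to0$. With the logarithmic metrics that integral is bounded, because the logarithmic sequence is exact across $Z_0$. Subtracting gives
$$\log\|e\|_Q^2=B(t)+O(1).$$

Next, $B=O(\log|t|)$. For $\iota:T_Z(-\log Z_0)\to T_Z$, the Bott–Chern form is obtained by integrating over $u\in\mathbb P^1$ the product of $\log|u|^2$ and a characteristic form of the graph of $u\iota$. Choose a modification of $Z\times\mathbb P^1$ on which this graph extends as a subbundle and $t,u$ are locally monomial. There we integrate a smooth form times $\log|u|^2$ over a level set of $t$, which gives $O(\log|t|)$. The contribution of $T_C$ is clearly $O(\log|t|)$.

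The right side of (2.3) has density $O(|\log|t||^m)$, so it has a continuous local potential. Hence $B=c\log|t|^2+O(1)$. By Stokes' theorem,
$$c=\int_Z(\operatorname{Td}T'_f-\operatorname{Td}T_f)\operatorname{ch}\mathcal E.$$
Now
$$\frac{\operatorname{Td}T_f}{\operatorname{Td}T'_f}=\frac{\prod\operatorname{Td}(E_i)}{\operatorname{Td}(\sum E_i)}=1+\frac1{12}\sum_{i<i'}E_iE_{i'}+(\text{terms of degree}\ge3\text{ in the }E_i).$$
So (2.2) gives
$$12c=\sum_{i<i'}\int_{E_i\cap E_{i'}}c_{m-1}(T^{\log})=\sum_{i<i'}\chi\big((E_i\cap E_{i'})^\circ\big).$$

The sheaves $R^qf_*\Lambda^p(T^{\log})^*$ are the Deligne extensions of the Hodge bundles [Ste]. By Schmid's estimates [Sch], the logarithm of the Hodge norm of $e$ is $o(\log|t|)$. The integral generator has constant Hodge norm. Therefore $\tau_{\rm BCOV}(Z_t)=c\log|t|^2+o(\log|t|)$.

Summing over $J$ and using $\sum_{J'\subset J}w_{J'}=1/A_J$ proves the theorem. ∎

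## 3. The mirror family

### 3.1. The Cayley ring

Put $\nu=d+r$, $N=\chi(V)$ and $\mathsf L=L_1\cdots L_r$. On the torus $(\mathbb C^*)^\nu$ with coordinates $(x,y)$, let $\partial_1,\dots,\partial_\nu$ be the logarithmic derivations. Set
$$M_i=q^{\mu_i}x^{v_i}y_j\ \ (i\in\Pi_j),\qquad G=-\sum_j y_jf_j=\sum_i M_i-\sum_j y_j,\qquad g=y_1\cdots y_r.$$
Let $\mathcal C$ be the cone spanned by the exponents of the $M_i$ and $y_j$. Let $S$ be its semigroup ring, graded by degree in $y$.

Let $\psi_j$ be the function that is linear on the cones of the fan of $V$, equals $1$ at $v_i$ for $i\in\Pi_j$, and vanishes at the other $v_i$. It is convex, so $\mathcal C=\{(v,s):s_j\ge\psi_j(v)\}$. Consequently:

- $S$ has the basis $M^cy^b$, where the support of $c$ spans a cone of the fan.
- $S$ is generated in degree one and is Gorenstein, with interior ideal $gS$.
- Its Hilbert series is $\sum_k\dim H^{2k}(V)\,u^k/(1-u)^\nu$.

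A primitive collection $P$, with its nonzero effective class $\beta$, gives a relation
$$\prod_{i\in P}M_i=q^\beta M^c\prod_jy_j^{L_j\cdot\beta}.\tag{3.1}$$
By ampleness the right side lies in $gS$. So a proper face of $\mathcal C$ contains no primitive collection. Hence **the generators of any proper face are part of a lattice basis.**

Let $R=R(q)=S/(\partial_1G,\dots,\partial_\nu G)$. Identify $H_a$ with $q_a\partial_{q_a}G\in S_1$. In $R$ we then have $M_i=D_i$ and $y_j=L_j$. The basis above and (3.1) give
$$R/gR=H^*(V)/(\mathsf L),\quad\text{independently of }q.\tag{3.2}$$

Call $q$ *regular* if $\dim R<\infty$. In that case the $\partial_lG$ form a regular sequence, and $\dim R_k=\dim H^{2k}(V)$. By (3.2), $q$ is regular exactly when $Z_q=\{G=0\}\subset(\mathbb C^*)^\nu/\mathbb C^*$ is smooth.

Fix homogeneous polynomials $P_1,\dots,P_N$ in the $H_a$, of degrees $d_1\le\dots\le d_N=d$. Choose them to form a basis of $H^*(V)$ that contains a basis of $\mathsf LH^*(V)$. At $q=0$ the relations (3.1) define $H^*(V)$. So every small $q$ is regular, and the $P_i$ form a basis of $R(q)$.

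### 3.2. A smooth model

Fix a smooth projective fan $\Sigma$ refining the normal fans of the Newton polytopes of the $f_j$. Let $\overline Y_q$ be the closure of $U_q$ in its toric variety.

The boundary strata correspond to proper faces of $\mathcal C$. Each is therefore cut out transversally, and if nonempty it is a product of a torus and pairs of pants. Here a $k$-dimensional pair of pants is the complement of $k+2$ general hyperplanes in $\mathbb P^k$; its Euler characteristic is $(-1)^k$.

For regular $q$, it follows that $\overline Y_q$ is smooth with snc boundary, and all closed boundary strata have cohomology of type $(p,p)$. Along the divisor of a primitive ray $w$, the form $\omega$ has order $A-1$, where
$$A=-\sum_j\min\big(0,\langle w,v_i\rangle:i\in\Pi_j\big)\ge1.$$
By the definition in [FZ, §7],
$$\tau(Y_q)=\tau(\overline Y_q,\omega)+\frac{\chi(\overline Y_q,\omega)}{12}\log\|\omega\|^2+\mathrm{const}.\tag{3.3}$$

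We use the following theorem of Batyrev and Stienstra [Ba, Sti].

> Over the regular locus, $\mathcal M=S/\sum_l(\partial_l+\partial_lG)S$, with connection $q_a\partial_{q_a}+H_a$, is the Gauss–Manin system $H^{\nu-1}((\mathbb C^*)^{\nu-1},Z_q)$. The image of $S_{\le k}$ is $F^{\nu-1-k}$. The image of the interior ideal is $W_{\nu-2}H^{\nu-2}(Z_q)$. A monomial $\phi$ of degree $k>0$ corresponds to $\pm(k-1)!\operatorname{Res}(\phi\,G^{-k}d\log)$.

The image of $gS$ is generated by $g$ under the connection, because the $H_a$ and $\partial_lG$ span $S_1$.

Now apply the Cayley trick. Compactify $Z_q$ to $\overline Z_q$ in the projective bundle, with fibre coordinates $y_j$, over the toric variety of $\Sigma$. Then $H^*(\overline Z_q)$ is the sum of $H^*(\overline Y_q)(1-r)$ and toric classes. By the Cauchy–Fantappiè formula, the class of $g$ corresponds to a nonzero constant times $\omega$.

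The boundary strata of $\overline Z_q$ also come from proper faces of $\mathcal C$. So the Gysin sequence and the Lefschetz theorem show that $H^*(\overline Z_q)$ is the sum of $W_{\nu-2}H^{\nu-2}(Z_q)$ and classes of type $(p,p)$. We conclude that
$$\mathcal H=\operatorname{im}(gS\to\mathcal M),\qquad F^p\mathcal H=\mathcal H\cap\operatorname{im}S_{\le d-p},$$
and that the rest of $H^*(\overline Y_q)$ has type $(p,p)$.

Zhang's curvature formula [Zh, Theorem 0.4] says that $dd^c\tau(\overline Y_q,\omega)$ is the sum, with weights $w_J$, of the Hodge forms $\frac12\sum(-1)^{p+p'}(p-p')c_1(H^{p,p'})$ of the strata. Only $\mathcal H$ contributes. So for local holomorphic generators $e_p$ of $\det\operatorname{Gr}^p_F\mathcal H$,
$$\tau(\overline Y_q,\omega)+2\varepsilon\sum_p p\log\|e_p\|\quad\text{is pluriharmonic.}\tag{3.4}$$

### 3.3. Test curves

Linear relations among the generators of $\mathcal C$ correspond to classes $\beta\in H_2(V)$. Let $\xi=\sum\xi_aH_a$ have positive integer coefficients, and suppose $\xi\cdot\beta\neq0$ for every relation $\beta$ of minimal support. Such classes $\xi$ span $H^2(V)$.

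A *test curve* is a curve $q_a=q^0_at^{\xi_a}$, $t\in\mathbb C^*$, with $q^0$ general. Put $\xi_i=\operatorname{ord}_tq^{\mu_i}$, so that $\xi=\sum\xi_iD_i$.

By Kleiman transversality and the biduality theorem [GKZ, Ch. 1], a test curve meets the non-regular locus transversally, at finitely many *conifold points* $t_c$. At each of them $Z_q$ has a single node, and the corresponding critical value of $G/y_1$ vanishes to first order. On the curve, $\Delta=\prod_c(1-t/t_c)$.

**Proposition 3.1.** *We have $\chi(\overline Y_q,\omega)=\varepsilon\chi(X)$. On a test curve, $\tau(\overline Y_q,\omega)$ equals*

1. *$-\frac\varepsilon6\big(\int_Xc_{n-1}(X)\,\xi\big)\log|t|+o(\log|t|)$ as $t\to0$;*
2. *$O(\log|t|)$ as $t\to\infty$;*
3. *$(\kappa+o(1))\log|t-t_c|$ as $t\to t_c$, where $\kappa=\frac{n+1}{12}$ for $n$ odd and $\kappa=-\frac{n-2}{12}$ for $n$ even.*

*Proof.* For $w\in\mathbb R^d$, put
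$$u_j(w)=-\min\big(0,\langle w,v_i\rangle+\xi_i:i\in\Pi_j\big),\qquad A(w)=\sum_j u_j(w).$$
Let $K_j\subset\Pi_j\cup\{0_j\}$ index the terms attaining the $j$-th minimum, where $0_j$ stands for the term $0$. Put $K=\bigsqcup K_j$. By the choice of $\xi$, the generators of $\mathcal C$ indexed by $K$ are linearly independent.

After replacing $\xi$ by a multiple, [KKMS] provides a smooth projective fan in $\mathbb R^d\times\mathbb R_{\ge0}$ extending $\Sigma$, with rays at heights $0$ and $1$, such that the $u_j$ are affine on its cells at height one. By the linear independence just noted, the closure of the family is transverse to all orbits over $t=0$. So it satisfies the hypotheses of Theorem 2.1, with $m_i=A(w)$ at a vertex $w$. The same construction for $-\xi$ proves (2).

For a cell $\sigma$ at height one, let $E_\sigma^\circ$ be the corresponding stratum of the special fibre. Using lattice measures, define
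$$\zeta(s)=\sum_\sigma\chi(E_\sigma^\circ)\,s^{\dim\sigma}\int_\sigma e^{-sA}.$$
Each unbounded direction of a cell contributes a factor $1/A_j$. Therefore $\zeta(0)=\chi(\overline Y_q,\omega)$ and $\zeta'(0)=\mathsf K$. The first assertion and (1) now follow from the identity
$$\zeta(s)=\int_Xc(\Omega^1_X)\,e^{s\xi}.\tag{3.5}$$

We prove (3.5) by a computation similar in spirit to [AGIS]. The polyhedron
$$\mathcal P=\{(w,u):\ u_j\ge0,\ \ \langle w,v_i\rangle+\xi_i+u_j\ge0\ \ (i\in\Pi_j)\}$$
has as its slice at $u$ the polytope of the ample class $\xi+\sum u_jL_j$. So $\mathcal P$ is simple and unimodular. Its face $\mathcal P_K$ projects, by a lattice isomorphism, onto the closure of the set of $w$ with index set $K$.

The stratum of a cell in that set is empty unless all $|K_j|\ge2$. Otherwise it is a product of pairs of pants of dimensions $|K_j|-2$ and a torus of dimension $\dim\mathcal P_K-\dim\sigma$. Hence
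$$\zeta(s)=\sum_{K:\ \text{all }|K_j|\ge2}(-1)^{|K|}s^{\dim\mathcal P_K}\int_{\mathcal P_K}e^{-s\sum u_j}.$$
Volumes of faces of the slices are intersection numbers on $V$, and $\int_0^\infty se^{-su(1-L_j)}du=(1-L_j)^{-1}$. With the convention $D_{0_j}=1-L_j$, we get
$$s^{\dim\mathcal P_K}\int_{\mathcal P_K}e^{-s\sum u_j}=\int_Ve^{s\xi}\,\frac{\prod_{i\in K}D_i}{\prod_j(1-L_j)}.$$
Since $\sum_{i\in\Pi_j\cup\{0_j\}}D_i=1$, the subsets of size at most one contribute zero in total. So
$$\sum_{|K_j|\ge2}\ \prod_{i\in K_j}(-D_i)=\prod_{i\in\Pi_j\cup\{0_j\}}(1-D_i)=L_j\prod_{i\in\Pi_j}(1-D_i).$$
Adjunction now gives (3.5).

For (3), any $r-1$ of the equations $f_j$ are transverse, since they correspond to a proper face of $\mathcal C$. Taking them as local coordinates, we see that the family has a single singular point, of the form $z_0^2+\dots+z_n^2=t-t_c$. Set $t-t_c=s^2$ and blow up the node.

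The new open stratum is an affine quadric, homotopy equivalent to $S^n$, with $m_i=n-1$. The double locus is a projective quadric $Q^{n-1}$. So $\mathsf K=\chi(Q^{n-1})-(n-1)\chi(S^n)=12\kappa$. ∎

## 4. Oscillatory integrals and the distinguished sections

For $\lambda\in\mathbb C^\nu$, put $\mathcal W=G+\lambda\cdot\log(x,y)$. Let $\alpha$ be a nondegenerate critical point of $\mathcal W$, with critical value $u_\alpha$. For $\phi\in S$, write
$$\langle\phi\rangle_\alpha=e^{u_\alpha/z}\operatorname{Hess}_\alpha^{-1/2}\big(\phi(\alpha)+O(z)\big)$$
for the formal stationary phase expansion of $(-2\pi z)^{-\nu/2}\int\phi\,e^{\mathcal W/z}\,d\log x\,d\log y$. Its coefficients are holomorphic in parameters as long as $\alpha$ stays nondegenerate. It satisfies
$$\langle(z\partial_l+\partial_lG+\lambda_l)\phi\rangle_\alpha=0,\qquad zq_a\partial_{q_a}\langle\phi\rangle_\alpha=\langle(zq_a\partial_{q_a}+H_a)\phi\rangle_\alpha.\tag{4.1}$$

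Regard $\lambda$ as equivariant parameters, through $\sum_iv_{il}D_i=-\lambda_l$ for $l\le d$ and $L_j=\sum_{i\in\Pi_j}D_i+\lambda_{d+j}$. Define a series with values in equivariant cohomology:
$$\langle M^cy^b\rangle=q^{H/z}\sum_{\beta\text{ effective}}q^\beta\,\frac{\prod_j\prod_{k=0}^{L_j\cdot\beta+b_j-1}(L_j+kz)}{\prod_i\prod_{k=1}^{D_i\cdot\beta-c_i}(D_i+kz)}.\tag{4.2}$$
In particular $\langle g\rangle=\mathsf L\,q^{H/z}I$.

We recall Givental's comparison of the two brackets [Gi]. At a fixed point $\sigma$ of $V$, use $M_i$ $(i\in\sigma)$ and $y_j$ as coordinates. Then
$$\mathcal W=\sum_{i\in\sigma}(M_i-D_i|_\sigma\log M_i)+\sum_j(-y_j+L_j|_\sigma\log y_j)+\sum_aH_a|_\sigma\log q_a+\sum_{i\notin\sigma}M_i,$$
and the last sum is $O(q)$. So $\sigma$ determines a critical point for small $q$. Expand the exponential of the last sum and use $\Gamma(x+1)=x\Gamma(x)$ in each variable. This gives
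$$\langle\phi\rangle_\sigma=k_\sigma(z)\,\langle\phi\rangle|_\sigma,$$
with $k_\sigma$ independent of $q$.

By Stirling's formula, the expansion of $\int y^{\ell/z+h}e^{\pm y/z}\,d\log y$ is its leading term times
$$1+\frac{h^2-h+1/6}{2\ell}\,z+O(z^2).\tag{4.3}$$
Hence, up to a constant and a factor $e^{\mathrm{const}/z}$,
$$k_\sigma=1+\frac{c_\sigma}{12}z+O(z^2),\qquad c_\sigma=\sum_j\frac1{L_j|_\sigma}-\sum_{i\in\sigma}\frac1{D_i|_\sigma}.\tag{4.4}$$
By localisation, $\langle\cdot\rangle$ is well defined on $S$ and also satisfies (4.1).

Call an $N\times N$ matrix *graded* if its $(i,j)$ entry is a homogeneous polynomial in $(\lambda,z)$ of degree $d_i-d_j$. Birkhoff factorisation, order by order in $q$, gives a unique graded matrix $B^0(q)$ such that
$$\mathbb S_i:=\sum_jB^0_{ij}\langle P_j\rangle=q^{H/z}\big(P_i+O(1/z)\big).$$
Its diagonal blocks do not involve $\lambda$ or $z$. At $\lambda=0$ the series (4.2) converge, and by homogeneity the factorisation is a finite Gaussian elimination. So $B^0|_{\lambda=0}$ converges. The *symbol* of $\mathbb S_i$ is $\sum_{d_j=d_i}B^0_{ij}P_j\in R_{d_i}$.

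**Lemma 4.1.** *The symbol of $\mathbb S_i$ maps to $P_i$ under (3.2). We have $\operatorname{Gr}_F^p\mathcal H=(gR)_{d-p}$. The section $\eta_p$ is the wedge of the symbols of those $\mathbb S_i$ with $P_i\in\mathsf LH^*(V)$ and $d_i=d-p$. On a test curve, $\log\|\eta_p\|=o(\log|t|)$ as $t\to0$.*

*Proof.* Set $\lambda=0$. By ampleness, every term of (4.2) with $\beta\neq0$ is divisible by $\mathsf L$. So modulo $\mathsf L$, the series $q^{-H/z}\langle P_j\rangle$ is a polynomial in $z$ with constant term $P_j$. It follows that $q^{-H/z}\mathbb S_i\equiv P_i$. Setting $z=0$ proves the first claim.

Now set $z=1$. By (4.1), the bracket is a multivalued flat trivialisation $\mathcal M\to H^*(V)$. By (4.2) it maps $\mathcal H$ onto $\mathsf LH^*(V)$. We have $gR\subset\operatorname{Gr}_F\mathcal H$, and the dimensions agree by (3.2). This proves the second claim.

The logarithms of monodromy are the operators $2\pi iH_a$. By the weak and hard Lefschetz theorems for $X$, the subspace $W_{2p}$ is the part of $\mathsf LH^*(V)$ of complex degree at least $d-p$.

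For $P_i\in\mathsf LH^*(V)$, the section $\mathbb S_i$ lies in $F^{d-d_i}\mathcal H$. It equals $q^H(P_i+\text{higher degree})$, with coefficients holomorphic at $q=0$. So these sections form a frame of the Deligne extension adapted to both $F$ and $W$. This identifies $\eta_p$, and Schmid's estimates give the last claim. ∎

## 5. The Gromov–Witten side

### 5.1. Two known formulas

Let $F^{\rm qm}=\sum_{\beta\ne0}q^\beta\deg[Q^{0+}_{1,0}(X,\beta)]^{\rm vir}$ be the genus one quasimap potential.

Every primitive collection has at least $-K_V\cdot\beta\ge r$ elements. So the unstable locus has codimension at least $r$, and the affine cone of $X$ in Cox coordinates is a complete intersection. The wall-crossing theorem of Ciocan-Fontanine–Kim [CK2], proved for GIT quotients by Zhou [Zho], then gives
$$F^A(T(q))=F^{\rm qm}+\frac{\chi(X)}{24}\log I_0-\frac1{24}\sum_a\Big(\int_Xc_{n-1}(X)H_a\Big)\log q_a.\tag{5.1}$$

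Expand the matrix $\mathbb S=(\mathbb S_i|_\sigma)$ and the $I$-function at $z=0$:
$$\mathbb S=\Psi\big(1+zQ+O(z^2)\big)e^{u/z},\qquad q^{H/z}I|_\sigma=e^{u_\sigma/z}\big(r_\sigma+O(z)\big).$$
Here $u=\operatorname{diag}(u_\sigma)$ consists of the critical values, up to constants. The theorem of Kim–Lho [KL, Theorem 2.6], a quasimap version of Givental's genus one formula, reads
$$dF^{\rm qm}=\frac12\operatorname{tr}(Q\,du)+\frac1{24}\sum_\sigma\Big(c_\sigma\big(du_\sigma-\textstyle\sum_aH_a|_\sigma\,d\log q_a\big)-d\log r_\sigma\Big).\tag{5.2}$$

We explain the translation from their notation. Their hypothesis $R^1\pi_*L_j=0$ holds because $L_j$ is ample. Their loop term is defined by the two-point function
$$\sum_a\mathbb S'(\phi_a)(z_1)\otimes\mathbb S'(\phi^a)(z_2)/(z_1+z_2),$$
where $\mathbb S'$ is the twisted $S$-operator. By unitarity and the divisor equation, that term is $\frac12\operatorname{tr}(Q'du)$, with $Q'$ defined from $\mathbb S'$ as above.

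By [KL, Proposition 2.4] and [CK1], $q^{H/z}\mathbb S'(\gamma)=q^{H/z}(\gamma+O(1/z))$ is a combination of derivatives of $q^{H/z}I=\langle g\rangle/\mathsf L$, with coefficients polynomial in $z$. So $\mathsf L\,q^{H/z}\mathbb S'(\gamma)$ is such a combination of the $\mathbb S_i$. Its behaviour at $z=\infty$ forces the coefficients to be constant. Hence $Q'$ and $Q$ are conjugate by a diagonal matrix and have the same diagonal.

### 5.2. Frames on a test curve

Fix a test curve and put $h=(n+1)/2$. Near a conifold point, the Morse lemma gives a parameter $s$ on the curve and coordinates $\varrho=y_1,\zeta_1,\dots,\zeta_{\nu-1}$ in which
$$\mathcal W=\varrho\big(s+\textstyle\sum\zeta_i^2\big)+\ell\log\varrho+\varphi(\zeta,s),\qquad\ell=\sum_j\lambda_{d+j},\tag{5.3}$$
with $\varphi$ holomorphic.

**Lemma 5.1.** *At a conifold point, $\dim R_k=\dim H^{2k}(V)$ for $k\le d$. Let $\phi_i\in S_{d_i}$ give a basis of $R_{\le d}$, and let $\lambda$ be general. Then:*

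- *$\mathcal W$ has $N-1$ critical points $\alpha$, all nondegenerate;*
- *the matrix $(\phi_i(\alpha))_{i<N}$ is invertible;*
- *$\phi_N$ does not vanish at the node.*

*Proof.* Let $\mathcal B=S[w]/(\partial_lG+\lambda_lw)_l$, with $\deg w=1$. The part $w\neq0$ of $\operatorname{Proj}\mathcal B$ is a general fibre of the map $(\partial_lG)_l$. So it consists of nondegenerate critical points in the torus. The part $w=0$ is the node, and it is a reduced point by (5.3), since $\ell\ne0$.

Thus $\mathcal B$ is a reduced Gorenstein ring of dimension one, with Hilbert series $\sum\dim H^{2k}(V)u^k/(1-u)$. It is the coordinate ring of $N$ points.

By the Cayley–Bacharach property of Gorenstein sets of points [DGO], a form of degree less than $d$ that vanishes at $N-1$ of the points is zero. So $w:\mathcal B_{k-1}\to\mathcal B_k$ is injective for $k\le d$. This gives the dimensions of $R=\mathcal B/w\mathcal B$.

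The elements $w^{d-1-d_i}\phi_i$ with $i<N$ form a basis of $\mathcal B_{d-1}$. The same property then gives the invertibility. Finally, evaluation at the node is nonzero on $R_d=\mathbb C\phi_N$. ∎

So the $R_k$ with $k\le d$ are vector bundles on the whole curve $\mathbb C^*$, and by (3.2) the $(gR)_k$ are subbundles. Algebraic bundles on $\mathbb C^*$ are trivial. Choose $\phi_i\in S_{d_i}[t^{\pm1}]$ giving a global basis of $R_{\le d}$, and global generators $e_p$ of $\det(gR)_{d-p}$.

Write $\doteq$ for equality up to a term $a\log t+a'$ with $a,a'$ constant.

**Theorem 5.2.** *Put $c=(n+1)(3n-2)/48$. On a test curve, near $t=0$,*
$$F^{\rm qm}\doteq-c\log\Delta+\frac12\sum_{p=0}^np\log\frac{\eta_p}{e_p},\qquad\sum_{p=0}^n\log\frac{\eta_p}{e_p}\doteq h\log\Delta.$$

For $V=\mathbb P^d$ this recovers [KL, Theorem 1.1].

*Proof.* **Step 1: a one-form attached to a frame.** Let
$$\Phi=(\langle\phi_i\rangle_\alpha)=\Psi(1+zQ+\cdots)e^{u/z},$$
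where $\Psi$ and $Q$ now refer to $\Phi$. By (4.1) and induction on degree, any $\langle\phi\rangle$ with $\phi\in S_k$ is a combination of the $\langle\phi_j\rangle$. The coefficients are rational in $t$ and homogeneous polynomials of degree $k-d_j$ in $(\lambda,z)$. In particular
$$z\,d\Phi\,\Phi^{-1}=\Gamma_0+z\Gamma_1+\cdots$$
has $(i,j)$ entry of degree $d_i+1-d_j$, and $\Gamma_0=\Psi\,du\,\Psi^{-1}$.

With $\Lambda=\operatorname{diag}(d_i)$, define
$$\theta(\Phi)=\operatorname{tr}(Q\,du)-\operatorname{tr}(\Lambda\Gamma_1).$$
Let $B$ be an invertible graded matrix, and let $b_k$ be the determinant of its diagonal block of degree $k$. We claim that
$$\theta(B\Phi)=\theta(\Phi)-\sum_kk\,d\log b_k.\tag{5.4}$$

If $B$ is independent of $z$, then $Q$ is unchanged and $\Gamma_1$ becomes $dB\,B^{-1}+B\Gamma_1B^{-1}$. These matrices are block triangular, so (5.4) follows.

If $B=1+zB_1+\cdots$, the first trace increases by $\operatorname{tr}(B_1\Gamma_0)$. The second increases by
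$$\operatorname{tr}(\Lambda[B_1,\Gamma_0])=\sum_{i,j}(d_i-d_j)(B_1)_{ij}(\Gamma_0)_{ji}.$$
For degree reasons, only terms with $d_i=d_j+1$ are nonzero. So the two increments are equal. Every $B$ is a product of these two types, which proves (5.4).

**Step 2: reduction to a rational form.** Near $t=0$ we have $\mathbb S\operatorname{diag}(k_\sigma)=B\Phi$ for a graded matrix $B$. Its $b_k$ are meromorphic at $0$ and independent of $\lambda$. By Lemma 4.1 and (3.2),
$$\log b_{d-p}\doteq\log(\eta_p/e_p)\quad(0\le p\le n),\qquad\log b_k\doteq0\quad(k<r).\tag{5.5}$$

The matrix $z\,d\mathbb S\,\mathbb S^{-1}$ is polynomial in $z$ and bounded at $z=\infty$. So its $\Gamma_1$ vanishes. Also $r_\alpha$ is a constant times $g(\alpha)\operatorname{Hess}_\alpha^{-1/2}$. Combining (4.4), (5.2) and (5.4), we find that
$$\Theta:=\frac12\theta(\Phi)-\frac1{24}\,d\log\prod_\alpha g(\alpha)\operatorname{Hess}_\alpha^{-1/2}$$
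satisfies
$$\Theta=dF^{\rm qm}+\frac12\sum_kk\,d\log b_k+a(\lambda)\frac{dt}t.\tag{5.6}$$

The form $\Theta$ is algebraic and symmetric in the critical points, so it is rational in $(t,\lambda)$. By (5.6) it has at most a simple pole at $0$, and it is independent of $\lambda$ up to a multiple of $dt/t$. So at each point of the curve we may study it with a $\lambda$ that is general for that point.

**Step 3: regular points.** Here $(\partial_lG)_l:\operatorname{Spec}S\to\mathbb C^\nu$ is finite of degree $N$. A general fibre consists of $N$ nondegenerate critical points in the torus, and the $\phi_i$ span its coordinate ring. So $\Psi$ is holomorphic and invertible, and $\Theta$ is regular.

**Step 4: conifold points.** By Lemma 5.1, the first $N-1$ critical points are holomorphic in $s$. For the last one, substitute $\varrho=\varrho'/s$ and $\zeta=s^{1/2}\zeta'$ in (5.3). The phase becomes
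$$-\ell\log s+\varrho'\big(1+\textstyle\sum\zeta_i'^2\big)+\ell\log\varrho'+\varphi(s^{1/2}\zeta',s).$$
Apart from the first term, this is holomorphic in $s^{1/2}$. At $s=0$ it has a nondegenerate critical point, $\varrho'=-\ell$, $\zeta'=0$.

An amplitude of degree $k$ acquires the factor $s^{(\nu-1)/2-k}=s^{d-k-h}$. Therefore
$$\Phi=\widehat\Phi\,\operatorname{diag}(1,\dots,1,s^{-h})\,e^{u/z},$$
with $\widehat\Phi$ holomorphic in $s^{1/2}$. At $s=0$, the last column of $\widehat\Phi$ has only its last entry nonzero, and $\widehat\Phi$ is invertible by Lemma 5.1. Integrating first over $\zeta'$ shows that this entry is a constant times (4.3).

Since $du_N$ has residue $-\ell$,
$$\operatorname{Res}\operatorname{tr}(Q\,du)=-\tfrac12\big(h^2-h+\tfrac16\big).$$
The residue of $z\,d\Phi\,\Phi^{-1}$ has only its last row nonzero, with diagonal entry $-\ell-hz$. So $\operatorname{Res}\operatorname{tr}(\Lambda\Gamma_1)=-hd$. Finally, $g(\alpha)\operatorname{Hess}_\alpha^{-1/2}$ has order $d-r-h=h-1$ at the last critical point.

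Thus $\Theta$ has a simple pole, with residue
$$\frac{hd}2-\frac{h^2-h+1/6}4-\frac{h-1}{24}=\frac{hd}2-c.$$
We also see that $\det\Psi$ has order $-h$.

**Step 5: infinity.** Put $t=s^{-k}$ with $k$ sufficiently divisible. By the choice of $\xi$, the $s$-orders of the coefficients of $G$ define a regular triangulation of $\mathcal C$. Let $\psi$ be its convex piecewise linear function; its linear pieces are integral.

The monomials $[v]=s^{\psi(v)}(x,y)^v$, for lattice points $v\in\mathcal C$, span a $\mathbb C[s]$-algebra containing $G$. Its fibre $\overline S$ at $s=0$ is the deformed semigroup ring of the triangulation. This ring is Cohen–Macaulay, and the $\partial_lG$ form a regular sequence in it [Bo]. Choose monomials $[v]$ giving a basis of $\overline S/(\partial_lG)_l$. They give a basis of $R$ for general $s$. By (5.4), using them in place of the $\phi_i$ changes $\theta$ by a logarithmic form.

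For each maximal cone of the triangulation, rescale the torus by the corresponding linear piece of $\psi$. Then all $[v]$ are holomorphic in $s$, and so is $\mathcal W$ up to a multiple of $\log s$. For general $\lambda$, the limit phase has as many critical points as the normalised volume of the cone, all nondegenerate.

Together these $N$ points form a general fibre of the finite map $\operatorname{Spec}\overline S\to\mathbb C^\nu$. So $\Psi$ is invertible at $s=0$, the matrix $\Phi e^{-u/z}$ is holomorphic, and $du$ is logarithmic. Hence $\Theta$ has at most a simple pole at infinity.

**Step 6: conclusion.** By Steps 2–5, $\Theta-(\frac{hd}2-c)\,d\log\Delta$ is a constant multiple of $dt/t$.

For any frame, $\operatorname{tr}\Gamma_1=d\log\det\Psi$, and this vanishes for $\mathbb S$. So $\prod b_k$ is a constant times $1/\det\Psi$, where $\Psi$ belongs to $\Phi$. The function $(\det\Psi)^2$ is rational, so Steps 3 and 4 give $\sum\log b_k\doteq h\log\Delta$. Substituting into (5.6) gives
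$$F^{\rm qm}\doteq-c\log\Delta+\frac12\sum_k(d-k)\log b_k.$$
Now apply (5.5). ∎

## 6. Comparison of the two sides

**Lemma 6.1.** *At a conifold point, $\log\|e_p\|=(o_p+o(1))\log|s|$, where $o_p=0$ for $p>n/2$, $o_{n/2}=-\frac12$, and $o_p=-1$ for $p<n/2$.*

*Proof.* Let $\overline{\mathcal H}$ be the Deligne extension, taken over $s^{1/2}$ if $n$ is even. By Schmid's estimates, the formula holds with $o_p$ equal to the order of $e_p$ in $\det\operatorname{Gr}_F^p\overline{\mathcal H}$. We first show that the stated values are lower bounds.

Let $\delta$ be the vanishing class. The form $\omega$ generates the dualising sheaf at the node. So by Picard–Lefschetz theory its singular part is a unit times $s^{h-1}\delta$ for $n$ even, and a unit times $s^{h-1}(\log s)\,\delta$ for $n$ odd. Thus for a holomorphic differential operator $P$ of order at most $k$ in the variables $q$,
$$P\omega\equiv v_P(s)\,s^{h-1-k}\,\delta\pmod{\overline{\mathcal H}},$$
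with $v_P$ holomorphic. For $P=\partial_s^k$ and $k>h-1$, the function $v_P$ is a unit.

Let $k=n-p$. The module $(gR)_{d-p}$ is spanned by $g$ times monomials of degree $k$ in the $H_a$. So it is the image in $\operatorname{Gr}_F^p$ of these sections $P\omega$. Choose a basis represented by such sections. After elementary operations, all but one have $v_P=0$ and so lie in $\overline{\mathcal H}$. Call the remaining one $\vartheta$. There are three cases.

- If $k\le h-1$, then $\vartheta\in\overline{\mathcal H}$.
- If $k=h-\frac12$ or $k=h$, then $s^{k-h+1}\vartheta\in\overline{\mathcal H}$.
- If $k>h$, then $s\vartheta$ minus a holomorphic multiple of $\partial_s^{k-1}\omega$ lies in $\overline{\mathcal H}$. It has the same class in $\operatorname{Gr}^p_F$ as $s\vartheta$.

This proves the lower bounds, and their sum is $-h$.

The section $\bigotimes\eta_p$ of $\det\mathcal H$ is flat, so it has constant norm. The second formula of Theorem 5.2, continued analytically, therefore gives $\sum o_p=-h$. So every bound is an equality. ∎

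**Proof of Theorem A.** By Lemma 6.1, $2\sum p\,o_p$ equals $-(n^2-1)/4$ for $n$ odd and $-n^2/4$ for $n$ even. With $\kappa$ as in Proposition 3.1, in both cases
$$\kappa+2\varepsilon\sum_p p\,o_p=-\varepsilon\,\frac{(n+1)(3n-2)}{12}=-4\varepsilon c.$$

On a test curve, consider
$$\tau(\overline Y_q,\omega)+2\varepsilon\sum_p p\log\|e_p\|+4\varepsilon c\log|\Delta|.$$
By (3.4), this function is harmonic away from the conifold points. At those points it is $o(\log|s|)$, so it extends harmonically to $\mathbb C^*$. At $0$ and $\infty$ it is $O(\log|t|)$, by Proposition 3.1 and because the $e_p$ are algebraic sections of Hodge bundles. Hence it equals $a\log|t|+a'$ for some constants $a,a'$.

Now put
$$E(q)=\tau(\overline Y_q,\omega)+2\varepsilon\sum_p p\log\|\eta_p\|+\frac\varepsilon6\sum_a\Big(\int_Xc_{n-1}(X)H_a\Big)\log|q_a|.$$
By the previous paragraph and Theorem 5.2, on a test curve $E-4\varepsilon\operatorname{Re}F^{\rm qm}$ has the form $a\log|t|+a'$. By Proposition 3.1(1) and Lemma 4.1, it is $o(\log|t|)$ at $0$. So it is constant.

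The function $E$ is pluriharmonic on a punctured polydisc. So $\sum\xi_aq_a\partial_{q_a}E$ is a convergent Laurent series there. It agrees with $2\varepsilon\sum\xi_aq_a\partial_{q_a}F^{\rm qm}$ on $q^0t^\xi$ for general $q^0$, hence coefficient by coefficient. Thus $F^{\rm qm}$ converges. Since the admissible $\xi$ span $H^2(V)$,
$$E=4\varepsilon\operatorname{Re}F^{\rm qm}+\mathrm{const}$$
on the punctured polydisc. Combining this with (3.3), (5.1) and $\chi(\overline Y_q,\omega)=\varepsilon\chi(X)$ proves the theorem. ∎

**Proof of Corollary B.** On a test curve we may take $e_3=g$ and $e_2=\bigwedge_a gH_a$. Since $\langle g\rangle/I_0=\mathsf L(1+T+\cdots)$ at $\lambda=0$, $z=1$,
$$\frac{\eta_3}{e_3}=\frac1{I_0},\qquad\frac{\eta_2}{e_2}=I_0^{-\rho}\det\Big(\frac{\partial T_a}{\partial\log q_b}\Big)^{-1}.$$
The polarisation pairs $\eta_1$ and $\eta_2$ to a constant. By Lemma 6.1, it pairs $e_1$ and $e_2$ to a monomial divided by $\Delta$. So $\log(\eta_1/e_1)+\log(\eta_2/e_2)\doteq\log\Delta$. Theorem 5.2, with $c=7/12$, now gives
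$$F^{\rm qm}\doteq-\frac1{12}\log\Delta-\frac{3+\rho}2\log I_0-\frac12\log\det\frac{\partial T_a}{\partial\log q_b}.$$
Both sides are power series vanishing at $0$. So they are equal on every test curve, hence identically. Apply (5.1). ∎

## References

- [AE] G. Abánades-Joglar, D. Eriksson, *Genus one mirror symmetry and surfaces with trivial first Chern class*, arXiv:2611.34594.
- [AGIS] M. Abouzaid, S. Ganatra, H. Iritani, N. Sheridan, *The Gamma and Strominger–Yau–Zaslow conjectures: a tropical approach to periods*, Geom. Topol. 24 (2020).
- [Ba] V. Batyrev, *Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori*, Duke Math. J. 69 (1993).
- [BB] V. Batyrev, L. Borisov, *On Calabi–Yau complete intersections in toric varieties*, alg-geom/9412017.
- [BCOV] M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, Nuclear Phys. B 405 (1993); Comm. Math. Phys. 165 (1994).
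- [BGS] J.-M. Bismut, H. Gillet, C. Soulé, *Analytic torsion and holomorphic determinant bundles I–III*, Comm. Math. Phys. 115 (1988).
- [Bi] J.-M. Bismut, *Quillen metrics and singular fibres in arbitrary relative dimension*, J. Algebraic Geom. 6 (1997).
- [BL] J.-M. Bismut, G. Lebeau, *Complex immersions and Quillen metrics*, Publ. Math. IHÉS 74 (1991).
- [Bo] L. Borisov, *String cohomology of a toroidal singularity*, J. Algebraic Geom. 9 (2000).
- [CK1] I. Ciocan-Fontanine, B. Kim, *Big I-functions*, Adv. Stud. Pure Math. 69 (2016).
- [CK2] I. Ciocan-Fontanine, B. Kim, *Quasimap wall-crossings and mirror symmetry*, Publ. Math. IHÉS 131 (2020).
- [DGO] E. Davis, A. Geramita, F. Orecchia, *Gorenstein algebras and the Cayley–Bacharach theorem*, Proc. AMS 93 (1985).
- [EF] D. Eriksson, G. Freixas i Montplet, *Spectrum of singularities, analytic torsion and Calabi–Yau degenerations*, arXiv:2609.12849.
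- [EFM1] D. Eriksson, G. Freixas i Montplet, C. Mourougane, *BCOV invariants of Calabi–Yau manifolds and degenerations of Hodge structures*, arXiv:1809.05452.
- [EFM2] D. Eriksson, G. Freixas i Montplet, C. Mourougane, *On genus one mirror symmetry in higher dimensions and the BCOV conjectures*, arXiv:1911.06734.
- [EP] D. Eriksson, M. Pochekai, *Genus one mirror symmetry for intersection of two cubics in $\mathbb P^5$*, arXiv:2410.08897.
- [FLY] H. Fang, Z. Lu, K.-I. Yoshikawa, *Analytic torsion for Calabi–Yau threefolds*, J. Differential Geom. 80 (2008).
- [FZ] L. Fu, Y. Zhang, *Motivic integration and birational invariance of BCOV invariants*, arXiv:2007.04835.
- [Gi] A. Givental, *A mirror theorem for toric complete intersections* (1998); *Elliptic Gromov–Witten invariants and the generalized mirror conjecture* (1998).
- [GKZ] I. Gelfand, M. Kapranov, A. Zelevinsky, *Discriminants, Resultants, and Multidimensional Determinants*, Birkhäuser, 1994.
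- [HKTY] S. Hosono, A. Klemm, S. Theisen, S.-T. Yau, *Mirror symmetry, mirror map and applications to complete intersection Calabi–Yau spaces*, Nuclear Phys. B 433 (1995).
- [KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339.
- [KL] B. Kim, H. Lho, *Mirror theorem for elliptic quasimap invariants*, arXiv:1506.03196.
- [Lh] H. Lho, *Gromov–Witten invariants of Calabi–Yau manifolds with two Kähler parameters*, arXiv:1804.04399.
- [Po] A. Popa, *The genus one Gromov–Witten invariants of Calabi–Yau complete intersections*, arXiv:1007.3534.
- [Sch] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).
- [Ste] J. Steenbrink, *Limits of Hodge structures*, Invent. Math. 31 (1976).
- [Sti] J. Stienstra, *Resonant hypergeometric systems and mirror symmetry*, alg-geom/9711002.
- [Yo] K.-I. Yoshikawa, *On the singularity of Quillen metrics*, Math. Ann. 337 (2007).
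- [Zh] Y. Zhang, *BCOV invariant and blow-up*, arXiv:2003.03805.
- [Zho] Y. Zhou, *Quasimap wall-crossing for GIT quotients*, arXiv:1911.02745.
- [Zi] A. Zinger, *The reduced genus 1 Gromov–Witten invariants of Calabi–Yau hypersurfaces*, J. Amer. Math. Soc. 22 (2009).
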